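\documentclass[11pt]{article}

\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage[top=21mm, bottom=22mm, left=21mm, right=21mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\vol}{vol}

\title{Coloring Euclidean space below the Larman--Rogers bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\sloppy

\begin{abstract}
We prove three bounds on the chromatic numbers of distance graphs.
\begin{enumerate}
\setlength{\itemsep}{0pt}
\item The points of $\R^d$ can be colored with $(3\sqrt3/2+o(1))^d=(2.598\ldots+o(1))^d$ colors so that no two points at distance one receive the same color. This is an exponential improvement of the bound $(3+o(1))^d$ of Larman and Rogers from 1972.
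\item For an arbitrary norm on $\R^d$, $(3+o(1))^d$ colors suffice. This improves the bound $(4+o(1))^d$ of Kupavskii.
\item There are sets of $n$ points in the plane, no three on a line and no four on a circle, whose integer distance graph is triangle-free and has chromatic number $n^{1/15-o(1)}$. This improves a polylogarithmic bound of Tomon to a polynomial one.
\end{enumerate}
\end{abstract}

\section{Introduction}

Take a set of points in a real space, and join two of them whenever their distance belongs to a prescribed set. How many colors can the resulting graph need? The question has been studied since the 1950's, and it has inspired methods that reach far beyond geometry, the Frankl--Wilson theorem \cite{FW} being one example.

Recently, Tomon \cite{Tomon} showed that in several geometric families of graphs, the chromatic number stays large even if short cycles are forbidden. For unit distance graphs, he proved that a lower bound on the girth has no effect at all on the largest possible chromatic number. What is left of that problem is therefore its oldest case, the chromatic number of the space itself. Our main result lowers the base of the exponential upper bound for this quantity. Altogether, we consider:
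\begin{enumerate}
\setlength{\itemsep}{0pt}
\item unit distance graphs in Euclidean space,
\item unit distance graphs in arbitrary normed spaces,
\item integer distance graphs of planar point sets in strong general position.
\end{enumerate}

\subsection{Unit distance graphs}

Let $\chi(\R^d)$ be the least number of colors in a coloring of $\R^d$ in which points at Euclidean distance 1 always get different colors. By compactness, this is also the largest chromatic number of a finite \emph{unit distance graph} in $\R^d$, that is, of a graph whose vertices are points of $\R^d$ and whose edges all have length 1. The case $d=2$ is the Hadwiger--Nelson problem.

Frankl and Wilson \cite{FW} proved in 1981 that $\chi(\R^d)$ is exponential in $d$, and Raigorodskii \cite{Raig} raised their bound to $(1.239+o(1))^d$. Very recently, Davies improved this to $(2+o(1))^d$; see \cite[Section 5.3]{AKKR}. From the other side, Larman and Rogers \cite{LR} proved in 1972 that
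$$\chi(\R^d)\leq (3+o(1))^d.$$
Prosanov \cite{Pros} found another proof of this bound, and better colorings are known in certain small dimensions \cite{ABPR}. To our knowledge, however, the base 3 has not been lowered, and it is quoted as the record in \cite{Tomon}. We replace it by $3\sqrt3/2<2.599$.

\begin{theorem}\label{thm:main}
For every $d\geq 2$,
$$\chi(\R^d)\leq 50\,d\log (5d^2)\cdot\left(\frac{3\sqrt3}{2}\right)^d.$$
\end{theorem}

Our coloring is periodic and its color classes are unions of small cubes, so the same bound holds for the measurable chromatic number. If only one color class is needed, the polynomial factor disappears.

\begin{theorem}\label{thm:density}
Let $d\geq 2$ and $\delta=\frac{1}{2e}(3\sqrt3/2)^{-d}$. There is a periodic measurable subset of $\R^d$ of density at least $\delta$ with no two points at distance 1. Also, every $n$-vertex unit distance graph in $\R^d$ has an independent set of size at least $\delta n$.
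\end{theorem}

One obtains the base 3 by starting with a saturated packing of balls and shrinking each Voronoi cell by a factor of 3 towards its center. We take a different piece of the cell: we push each facet inwards by $1/2$, and intersect what remains with the ball of diameter 1 around the center. This is the shape used by Croft \cite{Croft} for the hexagonal lattice in the plane. The new observation concerns high dimensions, where we choose the centers at random. We take so many of them that a typical ball is cut by exponentially many facets, and we show that it still keeps a constant fraction of its volume on average.

We do not determine the growth rate of $\chi(\R^d)$: its base is now known to lie between $2$ and $3\sqrt3/2$. We do show, in Proposition \ref{prop:optimal}, that no other way of resolving conflicts between pairs of balls gives a smaller base in our argument.

\subsection{Normed spaces}

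For a norm $\|\cdot\|$ on $\R^d$, define $\chi(\R^d,\|\cdot\|)$ in the same way, with distances measured in this norm. The maximum norm needs $2^d$ colors. F\"uredi and Kang \cite{FK} showed that $(5+o(1))^d$ colors suffice for every norm, and the best bound we are aware of is $(4+o(1))^d$, due to Kupavskii \cite{Kup}. A simpler version of our coloring shows that the Larman--Rogers bound holds in every normed space.

\begin{theorem}\label{thm:norm}
For every $d\geq 2$ and every norm on $\R^d$, we have
$\chi(\R^d,\|\cdot\|)\leq 50\,d\log (5d^2)\cdot 3^d$.
\end{theorem}

\subsection{Integer distance graphs}

In the \emph{integer distance graph} of a planar point set, two points are adjacent exactly if their distance is an integer. Points on a line or on a circle can form arbitrarily large cliques, so it is customary to assume \emph{strong general position}: no line contains three of the points, and no circle contains four. Andr\'asfai and Erd\H{o}s asked whether the chromatic number can be unbounded under this assumption. As reported in \cite[Section 1.3]{Tomon}, the Star Fleet project answered this positively, using the Hales--Jewett theorem and rational configurations of tangent circles. Tomon \cite{Tomon} then obtained $n$-point examples of chromatic number $(\log n)^{1/2-o(1)}$ by sampling the integer grid. We show that the chromatic number can be polynomial in $n$, even without triangles.

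\begin{theorem}\label{thm:integer}
For infinitely many $n$, some set of $n$ points in the plane is in strong general position and has a triangle-free integer distance graph of independence number $O(n^{14/15}(\log n)^2)$. In particular, the chromatic number of this graph is $\Omega(n^{1/15}/(\log n)^2)$.
\end{theorem}

\bigskip
\noindent
\textbf{Organization.} Section \ref{sect:prelim} fixes notation and lists the standard tools we use. Theorems \ref{thm:main} and \ref{thm:density} are proved in Section \ref{sect:euclid}, and Theorem \ref{thm:norm} in Section \ref{sect:norm}. Section \ref{sect:integer}, which is independent of these two sections, contains the proof of Theorem \ref{thm:integer}.

\section{Preliminaries}\label{sect:prelim}

Logarithms are natural. We write $|\cdot|$ for the Euclidean norm, and $\kappa_d$ for the volume of the Euclidean unit ball in $\R^d$. Call a norm $\|\cdot\|$ on $\R^d$ \emph{normalized} if
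$$\|x\|_\infty\leq \|x\|\leq \|x\|_1\quad\text{for every }x\in\R^d.$$
The Euclidean norm is normalized. By Auerbach's lemma, every norm becomes normalized after a linear change of coordinates.

The remaining two tools are needed only in Section \ref{sect:integer}. The first is the graph container lemma of Kleitman and Winston \cite{KW}, whose short proof we recall. Here $\Delta$ denotes the maximum degree.

\begin{lemma}\label{lemma:container}
Let $G$ be a graph on $N$ vertices, let $\beta\in(0,1)$, let $q$ be a positive integer, and let $R>e^{-\beta q}N$. Suppose that $\Delta(G[U])\geq \beta|U|$ for every set $U$ of at least $R$ vertices. Then there is a family of at most $(N+1)^q$ sets, each of size at most $R+q$, such that every independent set of $G$ is a subset of one of them.
\end{lemma}

\begin{proof}
Order the vertices, and let $I$ be independent. Begin with $S=\emptyset$ and $T=V(G)$. While $|T|\geq R$, take the first vertex $v$ of maximum degree in $G[T]$ and delete it from $T$. If $v\in I$, then also add $v$ to $S$ and delete its neighbors from $T$. We always have $I\subset S\cup T$. Each addition to $S$ multiplies $|T|$ by at most $1-\beta$, so $|S|\leq q$ at the end. Running the process with the final $S$ in place of $I$ produces the same steps, so the final $S$ determines the final $T$. The sets $S\cup T$ form the required family.
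\end{proof}

The second tool is a special case of Hilbert's irreducibility theorem, see \cite[Chapter 9]{Serre}.

\begin{lemma}\label{lemma:hilbert}
Let $H,P_1,\dots,P_\ell$ be polynomials in several variables over $\Q$, where $H\neq 0$ and no $P_i$ is the square of a polynomial. Then there is a rational point at which $H$ does not vanish and no $P_i$ takes the value of a rational square.
\end{lemma}

\section{Unit distance graphs in Euclidean space}\label{sect:euclid}

We derive Theorems \ref{thm:main} and \ref{thm:density} from a general statement, which we will reuse for other norms. Fix a normalized norm $\|\cdot\|$ on $\R^d$ and a parameter $a\in(0,1]$, and put
$$b=2-a\qquad\text{and}\qquad Y=\{y\in\R^d:\|y\|<a/2\}.$$
We are going to place a copy of $Y$ around each point of a random set of centers. A point at position $y$ relative to its center is discarded if there is another center at a relative position in a certain set $F(y)$. The following definition says what we need from these sets.

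A \emph{separation rule} with parameter $a$ is a Borel set $F\subset Y\times\R^d$ whose sections $F(y)=\{z:(y,z)\in F\}$ have the following two properties.
\begin{itemize}
\item[(R1)] If $z\in F(y)$, then $\|z\|\leq 2$.
\item[(R2)] If $y,y'\in Y$, $z\notin F(y)$ and $-z\notin F(y')$, then $\|z+y'-y\|>b$.
\end{itemize}
The \emph{cost} of the rule is $\sup_{y\in Y}\vol F(y)/\vol Y$.

\begin{theorem}\label{thm:rule}
Let $d\geq2$, and suppose that there is a separation rule with parameter $a$ and cost at most $c$.
\begin{enumerate}
\item There is a random Borel set $A\subset \R^d$, invariant under translations by $5\Z^d$, such that no two points of $A$ have their distance in $[a,b]$, and $\mathbb{P}(w\in A)\geq \frac{1}{2ec}$ for every $w\in\R^d$.
\item If $a=1-1/d$, then $\chi(\R^d,\|\cdot\|)\leq 2ec\, d\log(5d^2)+1$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lemma:euclid}
For every $d\geq 2$ and $a\in(0,1]$, the Euclidean norm has a separation rule with parameter $a$ and cost at most $(b/a)^d(3\sqrt3/2)^d$.
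\end{lemma}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:density} given Theorem \ref{thm:rule} and Lemma \ref{lemma:euclid}]
First take $a=1-1/d$. The quantity
$$d\log\frac{b}{a}=d\log \frac{1+1/d}{1-1/d}=2\sum_{j\geq0}\frac{d^{-2j}}{2j+1}$$
is decreasing in $d$, and equals $\log 9$ at $d=2$. Hence
\begin{equation}\label{eq:nine}
(b/a)^d\leq 9.
\end{equation}
Part 2 of Theorem \ref{thm:rule} thus applies with $c=9(3\sqrt3/2)^d$. Since $18e<49$, Theorem \ref{thm:main} follows.

Next take $a=b=1$, and let $A$ be the set given by part 1 with $c=(3\sqrt3/2)^d$. Then $A$ contains no two points at distance 1. Its expected density is at least $\delta$, and the expected number of its points among any $n$ given points is at least $\delta n$. This proves Theorem \ref{thm:density}.
\end{proof}

It remains to prove the two statements. We begin by turning a rule into a coloring.

\begin{proof}[Proof of Theorem \ref{thm:rule}]
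Let $V=\sup_{y\in Y}\vol F(y)$. By (R1), every $F(y)$ is a subset of $[-2,2]^d$, so $V\leq 4^d$. Applying (R2) with $y=y'$, we see that $F(y)$ contains $z$ or $-z$ whenever $\|z\|\leq b$, so $V>0$. Set
$$f=V/5^d\in(0,1)\qquad\text{and}\qquad N=\lfloor 1/f\rfloor\geq \frac{1}{2f}.$$

\medskip
1. Write $\Lambda=5\Z^d$. Choose $x_1,\dots,x_N\in[0,5)^d$ independently and uniformly. Almost surely these points are distinct, and we assume that they are. Let $X=\bigcup_{i}(x_i+\Lambda)$ be the set of \emph{centers}. The \emph{block} of a center $x\in X$ is
$$K_x=\{x+y:\ y\in Y,\text{ and }x'-x\notin F(y)\text{ for every }x'\in X\setminus\{x\}\},$$
and we define $A=\bigcup_{x\in X}K_x$. This set is Borel and $\Lambda$-invariant.

\begin{claim}\label{claim:blocks}
Points of the same block are at distance less than $a$. Points of blocks with different centers are at distance more than $b$.
\end{claim}

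\begin{proof}
The first statement holds because $K_x\subset x+Y$. For the second, let $x+y\in K_x$ and $x'+y'\in K_{x'}$ with $x\neq x'$, and put $z=x'-x$. Then $z\notin F(y)$ and $-z\notin F(y')$. By (R2), the distance $\|z+y'-y\|$ of the two points exceeds $b$.
\end{proof}

Thus no distance in $[a,b]$ occurs in $A$. Now fix $w\in\R^d$, and let $E_i$ be the event that $w\in K_x$ for some $x\in x_i+\Lambda$. The blocks are disjoint by Claim \ref{claim:blocks}, so the events $E_1,\dots,E_N$ are disjoint as well.

As $Y\subset(-1/2,1/2)^d$, the probability that $y=w-x\in Y$ for some $x\in x_i+\Lambda$ is exactly $\vol Y/5^d$. Condition on a value of $x_i$ for which this happens. The other points of $x_i+\Lambda$ are at distance at least 5 from $x$, so they avoid $x+F(y)$ by (R1). For $j\neq i$, the set $x_j+\Lambda$ meets $x+F(y)$ with probability at most $\vol F(y)/5^d\leq f$, and these events are independent. The conditional probability of $E_i$ is therefore at least
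$$(1-f)^{N-1}\geq(1-f)^{1/f-1}\geq 1/e.$$
Summing over $i$, we get
$$\mathbb{P}(w\in A)\geq \frac{N\vol Y}{e\,5^d}\geq\frac{\vol Y}{2eV}\geq \frac1{2ec}.$$

\medskip
2. Tile $\R^d$ by the half-open cubes of the grid $d^{-2}\Z^d$. The midpoints of the cubes fall into $(5d^2)^d$ classes modulo $\Lambda$. Let $m=\lfloor 2ec\,d\log(5d^2)\rfloor+1$, and let $A_1,\dots,A_m$ be independent copies of $A$. The probability that some midpoint belongs to none of them is at most
$$(5d^2)^d\exp\left(-\frac{m}{2ec}\right)<1.$$
Fix an outcome in which every midpoint is covered, and color each cube by the least $i$ such that $A_i$ contains its midpoint.

The norm is normalized, so every point is within distance $d\cdot\frac{1}{2d^2}=\frac1{2d}$ of the midpoint of its cube. If two points are at distance 1, then the distance of the corresponding midpoints lies in $[1-1/d,1+1/d]=[a,b]$. No $A_i$ contains both of these midpoints, so the two points have different colors.
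\end{proof}

Next, we construct the Euclidean rule. Its cost is governed by the moment
$$M_d=\mathbb{E}(1+u_1)^d,$$
where $u=(u_1,\dots,u_d)$ is a uniform random point of the unit sphere in $\R^d$. Write $\rho=3\sqrt3/4$.

\begin{lemma}\label{lemma:moment}
For every $d\geq 2$, we have $\rho^{d-1}\leq M_d\leq\rho^d$.
\end{lemma}

\begin{proof}
Let $h=d-1$. The density of $u_1$ on $(-1,1)$ is proportional to $(1-t^2)^{h/2-1}$, so $(1+u_1)/2$ has the beta distribution with both parameters equal to $h/2$. By the formula for the moments of this distribution,
$$M_d=2^d\prod_{j=0}^{d-1}\frac{h/2+j}{h+j}=\prod_{j=0}^{h}\frac{1+2j/h}{1+j/h}.$$
In other words, $\log M_d=\sum_{j=0}^h\varphi(j/h)$, where $\varphi(t)=\log(1+2t)-\log(1+t)$. We have $\varphi(0)=0$, $\varphi(1)=\log(3/2)$, and
$$\int_0^1\varphi(t)\,dt=\left(\tfrac32\log 3-1\right)-(2\log2-1)=\log\rho.$$
The derivative $\varphi'(t)=\frac{1}{(1+2t)(1+t)}$ is positive and decreasing on $[0,1]$, so $\varphi$ is increasing and concave there. Monotonicity gives $\log M_d\geq h\log\rho$. By concavity, the trapezoid rule underestimates the integral, which gives
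$$\log M_d-\tfrac12\log(3/2)\leq h\log\rho.$$
Finally, $\sqrt{3/2}\leq\rho$ because $\rho^2=27/16$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:euclid}]
For $y\in Y$, define
\begin{equation}\label{eq:rule}
F^*(y)=\{tu:\ |u|=1,\ 0\leq t\leq b+2\langle y,u\rangle\}.
\end{equation}
Since $2|y|<a\leq b$, the number $b+2\langle y,u\rangle$ lies between $0$ and $a+b=2$. In particular, $0\in F^*(y)$ and (R1) holds.

To check (R2), let $z\notin F^*(y)$ and $-z\notin F^*(y')$. Then $z\neq0$, and for $u=z/|z|$ we have
$$|z|>b+2\langle y,u\rangle\qquad\text{and}\qquad |z|>b-2\langle y',u\rangle.$$
The average of these two inequalities says that $\langle z+y'-y,u\rangle>b$. Hence $|z+y'-y|>b$.

It remains to estimate the cost. Integrating in polar coordinates, and using the rotational invariance of $u$, we find
\begin{equation}\label{eq:volume}
\vol F^*(y)=\kappa_d\,\mathbb{E}(b+2\langle y,u\rangle)^d=\kappa_d\,b^d\,\mathbb{E}(1+su_1)^d,\qquad\text{where }s=2|y|/b\leq 1.
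\end{equation}
The odd moments of $u_1$ vanish, so $\mathbb{E}(1+su_1)^d$ is a polynomial in $s$ with nonnegative coefficients. It is thus at most its value $M_d$ at $s=1$. As $\vol Y=\kappa_d(a/2)^d$, Lemma \ref{lemma:moment} bounds the cost by
$$(2b/a)^dM_d\leq (b/a)^d(2\rho)^d,$$
and $2\rho=3\sqrt3/2$.
\end{proof}

\noindent
\textbf{Discussion.} The constant has a simple geometric meaning. Let $a=b=1$. A center at distance $1+t$ cuts off a cap at height $t/2$ from the ball of radius $1/2$, and this cap has relative volume about $(1-t^2)^{d/2}$. The number of centers at this distance is proportional to about $(1+t)^d$. The product $(1+t)\sqrt{1-t^2}$ is largest at $t=1/2$, where it equals $\rho$. So nearly all of the lost volume is taken by centers at distance about $3/2$. Centers at distance close to 2 are far more numerous, but their caps are negligible. Computations of this type are familiar from random coding bounds, and the passage from one dense set to a coloring is the usual random covering argument, used also in \cite{LR,Pros}.

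One may ask whether a rule that cuts along curved surfaces, or treats two conflicting balls unequally, could be cheaper. It can save at most a constant factor.

\begin{proposition}\label{prop:optimal}
Every separation rule for the Euclidean norm with parameter $a=1$ has cost at least $\frac1{11}(3\sqrt3/2)^d$.
\end{proposition}

\begin{proof}
Let $F$ be such a rule, and let $F^*$ be the rule (\ref{eq:rule}). For $z\neq 0$, put $u=z/|z|$ and $y'=y-2\langle y,u\rangle u$. The map $(y,z)\mapsto(y',-z)$ is a measure-preserving involution. It maps $F^*$ to itself, because $\langle y',-u\rangle=\langle y,u\rangle$. If $(y,z)\in F^*$, then $|z|-2\langle y,u\rangle\in(-1,1]$, so the vector $z+y'-y=(|z|-2\langle y,u\rangle)u$ has length at most 1. By (R2), $F$ contains $(y,z)$ or $(y',-z)$. Hence the measure of $F$ is at least half the measure of $F^*$.

On half of $Y$ by volume, the number $s=2|y|$ satisfies $s^d\geq1/2$. For such $y$, (\ref{eq:volume}) and the nonnegativity of the coefficients give $\vol F^*(y)\geq\kappa_d s^dM_d\geq\kappa_dM_d/2$. So the average of $\vol F(y)$ over $Y$ is at least $\kappa_dM_d/8$. By Lemma \ref{lemma:moment}, the cost of $F$ is at least $2^dM_d/8\geq(2\rho)^d/(8\rho)$, and $8\rho<11$.
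\end{proof}

\section{Unit distance graphs in normed spaces}\label{sect:norm}

For a general norm, we discard a point as soon as it is close to the ball of any other center. This rule is not new: it is a form of the ball carving used for random partitions of metric spaces, see e.g.\ \cite{CKR}.

\begin{proof}[Proof of Theorem \ref{thm:norm}]
We may assume that the norm is normalized. Let $a=1-1/d$, and define
$$F(y)=\{z:\|z-y\|\leq b+a/2\}.$$
If $z\in F(y)$, then $\|z\|\leq \|y\|+b+a/2\leq 2$, which is (R1). If $z\notin F(y)$ and $y'\in Y$, then $\|z+y'-y\|\geq\|z-y\|-\|y'\|>b$, which implies (R2). The sets $F(y)$ and $Y$ are balls of the same norm, so by (\ref{eq:nine}) the cost is
$$\left(\frac{b+a/2}{a/2}\right)^d\leq\left(\frac{3b}{a}\right)^d\leq 9\cdot3^d.$$
Part 2 of Theorem \ref{thm:rule} completes the proof.
\end{proof}

\section{Integer distance graphs}\label{sect:integer}

For a finite set $V$ of symmetric $3\times3$ integer matrices, let $G_V$ be the graph on $V$ in which two matrices are adjacent if their difference has rank one. Theorem \ref{thm:integer} is an immediate consequence of the next two lemmas.

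\begin{lemma}\label{lemma:sample}
For every sufficiently large integer $k$, there is a set $V$ of size $\Theta(k^{15})$ such that $G_V$ is triangle-free and has independence number $O(k^{14}(\log k)^2)$.
\end{lemma}

\begin{lemma}\label{lemma:realize}
If $|V|\geq4$ and $G_V$ is triangle-free, then $G_V$ is isomorphic to the integer distance graph of a planar point set in strong general position.
\end{lemma}

The proof of the first lemma follows the sampling scheme of \cite[Section 8]{Tomon}.

\begin{proof}[Proof of Lemma \ref{lemma:sample}]
Let $m=k^3$, and let $W$ be the set of symmetric $3\times 3$ matrices with entries in $\{1,\dots,m\}$, so $|W|=k^{18}$. Call $w\in\Z^3$ primitive if its coordinates have greatest common divisor 1. The symmetric integer matrices of rank one are the matrices $\lambda ww^T$ with $w$ primitive and $\lambda$ a nonzero integer.

\begin{claim}\label{claim:degree}
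If $U\subset W$ and $|U|\geq12k^{17}$, then $\Delta(G_U)\geq|U|/(24k^{14})$.
\end{claim}

\begin{proof}
The number of primitive vectors in $\{1,\dots,k\}^3$ is at least $k^3(1-\sum_{j\geq2}j^{-3})\geq k^3/2$. Fix such a vector $w$, and partition $W$ by the lines $\{A+\lambda ww^T:\lambda\in\Z\}$. Each part is a clique. The entries of $ww^T$ lie between $1$ and $k^2$, so the first element of each part has an entry that is at most $k^2$. Hence there are at most $6k^2m^5=6k^{17}$ parts. By the Cauchy--Schwarz inequality, they contain at least
$$\frac{|U|^2}{12k^{17}}-\frac{|U|}{2}\geq\frac{|U|^2}{24k^{17}}$$
edges of $G_U$. Different vectors $w$ contribute different edges, so $G_U$ has at least $|U|^2/(48k^{14})$ edges. The claim follows by averaging.
\end{proof}

\begin{claim}\label{claim:triangles}
The graph $G_W$ has $O(m^8)$ triangles.
\end{claim}

\begin{proof}
If $w$ and $w'$ are linearly independent and $\lambda,\mu\neq0$, then $\lambda ww^T-\mu w'w'^T$ has rank two. So every triangle has the form $\{A,A+\lambda ww^T,A+\mu ww^T\}$ with $w$ primitive. There are $O(j^2)$ vectors $w$ with $\|w\|_\infty=j$, and for each of them there are at most $2m/j^2$ choices for each of $\lambda$ and $\mu$. The number of triangles is thus $O(m^6\sum_{j\geq1}j^2\cdot m^2/j^4)=O(m^8)$.
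\end{proof}

By Claim \ref{claim:degree}, Lemma \ref{lemma:container} applies to $G_W$ with $\beta=1/(24k^{14})$, $R=12k^{17}$ and $q=\lceil24k^{14}\log k\rceil$. For large $k$, it yields at most $\exp(19q\log k)$ containers, each of size at most $13k^{17}$.

Let $\eps\in(0,1)$ be a small absolute constant, and let $U$ contain each element of $W$ independently with probability $p=\eps k^{-3}$. Put $M=\lceil20q\log k\rceil=\Theta(k^{14}(\log k)^2)$. The probability that a given container has at least $M$ elements in $U$ is at most
$$\left(\frac{13ek^{17}p}{M}\right)^M\leq e^{-M}.$$
By the union bound, with probability $1-o(1)$ every independent set of $G_U$ has fewer than $M$ elements. By Chebyshev's inequality, $\eps k^{15}/2\leq|U|\leq2\eps k^{15}$ with probability $1-o(1)$. By Claim \ref{claim:triangles}, the expected number of triangles in $G_U$ is $O(\eps^3k^{15})$. So if $\eps$ is small enough, there are at most $\eps k^{15}/4$ triangles with probability at least $2/3$. Choose $U$ with all three properties, and obtain $V$ by deleting one vertex of each triangle.
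\end{proof}

For the second lemma, we use the quadratic form
$$Q(x,y,z)=x^2+y^2-z^2.$$
If $Q$ vanishes on the difference of two rational points, then their projections to the $xy$-plane are at rational distance. We first represent the edges of $G_V$ by this relation. We then apply an inversion, which preserves the relation and brings the projections into general position.

\begin{proof}[Proof of Lemma \ref{lemma:realize}]
Let $V=\{A_1,\dots,A_n\}$. For $\xi,\eta\in\Q^3$, define
$$u_i=(x_i,y_i,z_i)=\left(\xi^TA_i\xi-\eta^TA_i\eta,\ \ 2\xi^TA_i\eta,\ \ \xi^TA_i\xi+\eta^TA_i\eta\right).$$
For $i\neq j$ and $B=A_i-A_j$, we have
$$Q(u_i-u_j)=4\left((\xi^TB\eta)^2-(\xi^TB\xi)(\eta^TB\eta)\right).$$
As a polynomial in $\xi,\eta$, this is zero if $B$ has rank one. It is nonzero if $B$ has rank at least two, as one sees by diagonalizing $B$. The polynomial $y_i-y_j=2\xi^TB\eta$ is always nonzero. Hence we can fix $\xi,\eta$ such that $y_1,\dots,y_n$ are distinct, and for $i\neq j$,
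\begin{equation}\label{eq:null}
Q(u_i-u_j)=0\quad\Longleftrightarrow\quad A_iA_j\in E(G_V).
\end{equation}

Let $r,s,t$ be variables, and set
$$(X_i,Y_i,Z_i)=u_i-(r,s,t),\qquad Q_i=Q(X_i,Y_i,Z_i),\qquad v_i=\left(\frac{X_i}{Q_i},\frac{Y_i}{Q_i}\right).$$
The polynomials $Q_i\in\Q[r,s,t]$ are irreducible, since $Q$ has rank three. No two of them are proportional, since they have the same quadratic part and different linear parts. We show that $v_1,\dots,v_n$ are as required, up to scaling, for a suitable rational point $(r,s,t)$. In the next two claims, the indices $1,2,3,4$ stand for any four distinct indices.

\begin{claim}\label{claim:line}
The polynomial $D=\det(X_i,Y_i,Q_i)_{i=1,2,3}$ is not divisible by $Q_4$. In particular, $D\neq0$.
\end{claim}

\begin{proof}
Let $\Theta=\det(x_i,y_i,1)_{i=1,2,3}$. From the identity
$$Q_i+2rX_i+2sY_i=Q(u_i)+2tz_i-(r^2+s^2+t^2),$$
we get
$$D=\det\bigl(X_i,\,Y_i,\,Q(u_i)+2tz_i\bigr)_{i=1,2,3}-(r^2+s^2+t^2)\,\Theta.$$
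The determinant on the right is affine in $(r,s)$ and affine in $t$. So $D$ has degree at most two, and $r^2$ and $t^2$ have the same coefficient in $D$. In $Q_4$, their coefficients are $1$ and $-1$. Therefore $Q_4$ divides $D$ only if $D=0$.

Suppose that $D=0$. Then $\Theta=0$, so the three distinct points $(x_i,y_i)$ lie on a line. Let $\Pi\subset\R^3$ be the plane spanned by $(1,1,1)$ and $(y_1,y_2,y_3)$. As the $y_i$ are distinct, $(x_1,x_2,x_3)\in\Pi$. Choose $(r,s)$ outside the line. Then the columns $(X_i)_i$ and $(Y_i)_i$ are linearly independent, so they span $\Pi$. It follows that $(Q(u_i)+2tz_i)_i\in\Pi$ for every $t$, and hence both $(z_i)_i$ and $(Q(u_i))_i$ belong to $\Pi$.

Consequently, $u_i=u+y_iw$ for $i=1,2,3$ and some $u,w\in\R^3$. Moreover, the polynomial $y\mapsto Q(u+yw)$, of degree at most two, agrees with an affine function at three points. Its quadratic coefficient $Q(w)$ must then be zero. By (\ref{eq:null}), the matrices $A_1,A_2,A_3$ form a triangle, a contradiction.
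\end{proof}

\begin{claim}\label{claim:circle}
The polynomial $E=\det(X_i^2+Y_i^2,\,X_iQ_i,\,Y_iQ_i,\,Q_i^2)_{i=1,2,3,4}$ is nonzero.
\end{claim}

\begin{proof}
Modulo $Q_4$, only the first entry of the last row survives, so
$$E\equiv\pm(X_4^2+Y_4^2)\,Q_1Q_2Q_3\,D\pmod{Q_4}.$$
The irreducible polynomial $Q_4$ divides none of the factors on the right.
\end{proof}

Next, we compute the distances. Applying $Q$ to the difference of $(X_i,Y_i,Z_i)/Q_i$ and $(X_j,Y_j,Z_j)/Q_j$ gives $Q(u_i-u_j)/(Q_iQ_j)$. This can be rewritten as
\begin{equation}\label{eq:distance}
|v_i-v_j|^2=\frac{P_{ij}}{(Q_iQ_j)^2},\qquad\text{where}\quad P_{ij}=Q(u_i-u_j)\,Q_iQ_j+(Z_iQ_j-Z_jQ_i)^2.
\end{equation}

\begin{claim}\label{claim:square}
If $Q(u_i-u_j)\neq0$, then $P_{ij}$ is not the square of a polynomial.
\end{claim}

\begin{proof}
Let $T=Z_iQ_j-Z_jQ_i$. Its cubic terms cancel, so $\deg T\leq2$. If $P_{ij}=S^2$, then $\deg S\leq2$ and
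$$(S-T)(S+T)=Q(u_i-u_j)\,Q_iQ_j.$$
By unique factorization, one of the factors on the left is a constant multiple of $Q_i$, and the other is a constant multiple of $Q_j$. Hence $T=\mu Q_j-\nu Q_i$ for some constants $\mu,\nu$, that is, $(Z_i-\mu)Q_j=(Z_j-\nu)Q_i$. This is impossible, because $Q_j$ divides neither $Q_i$ nor the nonzero linear polynomial $Z_j-\nu$.
\end{proof}

Let $H$ be the product of all the $Q_i$, of the polynomials $D$ over all triples of indices, and of the polynomials $E$ over all quadruples. Then $H\neq0$ by Claims \ref{claim:line} and \ref{claim:circle}. By Lemma \ref{lemma:hilbert} and Claim \ref{claim:square}, there is a point $(r,s,t)\in\Q^3$ at which $H\neq0$, and at which $P_{ij}$ is not a rational square for any non-edge $A_iA_j$.

Evaluate $v_1,\dots,v_n$ at this point. Three of them are collinear only if the corresponding $D$ vanishes, and four of them are concyclic only if the corresponding $E$ vanishes. So they are distinct and in strong general position. By (\ref{eq:null}) and (\ref{eq:distance}), the distance $|v_i-v_j|$ is rational if and only if $A_iA_j$ is an edge. After multiplying all points by a common denominator of the rational distances, their integer distance graph is exactly $G_V$.
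\end{proof}

\noindent
\textbf{Discussion.} If $(x,y,z)$ is read as the circle with center $(x,y)$ and signed radius $z$, then (\ref{eq:null}) says that two circles are tangent. Thus, like the Star Fleet solution, our construction passes through rational tangency configurations. The graph that is sampled in \cite[Section 8]{Tomon} is the rank-one graph of symmetric $2\times2$ matrices, and it gives a logarithmic bound. Moving to $3\times3$ matrices makes the number of neighbors of a vertex polynomially larger than $m$, while the number of triangles per vertex remains $O(m^2)$. This is the source of the polynomial gain. We have no reason to think that the exponent $1/15$ is optimal.

\end{document}
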